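\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Comm}{\operatorname{Comm}}

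\begin{document}
\title{Baumslag's metabelian group, quasi-isometric rigidity, and plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An integer Laurent polynomial $f$ in two variables defines a metabelian group $\Gamma_f=\ZZ[x_1^{\pm1},x_2^{\pm1}]/(f)\rtimes\ZZ^2$. A line gives Baumslag's finitely presented group of infinite rank. We prove that every finitely generated group quasi-isometric to Baumslag's group is commensurable with it, up to a finite kernel. The same holds for $\Gamma_f$ whenever $f$ is irreducible, has a two-dimensional Newton polygon, and has finitely many zeros on the unit torus. The last condition is automatic when $\Gamma_f$ is finitely presented. This settles the rigidity and classification problems of Farb and Mosher for these groups.

There are two main steps. First, a quasi-isometrically embedded plane whose projection to $\ZZ^2$ has an invertible slope stays uniformly close to a coset of an abelian subgroup. We prove this by attaching to the plane a holomorphic function on an open subset of the curve $f=0$, and showing that integrality forces the function to be rational. Second, almost every quasi-isometry, for any invariant measure, has such a slope and lies at finite distance from a commensuration.
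\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Context} In 1972, Baumslag~\cite{Baumslag} exhibited a finitely presented metabelian group whose derived subgroup is free abelian of infinite rank:
\[
\langle a,s,t\mid [s,t]=1,\ [a,a^t]=1,\ a^s=aa^t\rangle\ \cong\ \ZZ\left[x^{\pm1},(1+x)^{-1}\right]\rtimes\ZZ^2 .
\]
Here the generators of $\ZZ^2$ act by multiplication by $x$ and $1+x$. This paper determines the finitely generated groups that are quasi-isometric to it.

Farb and Mosher ask which classes of solvable groups are quasi-isometrically rigid, and pose the classification of finitely presented nonpolycyclic metabelian groups up to quasi-isometry as a problem~\cite[Sections~1 and~6]{FMproblems}. Much is known in finite rank. Farb and Mosher treated the solvable Baumslag--Solitar groups and the finitely presented nonpolycyclic abelian-by-cyclic groups~\cite{FM98,FM00}. Taback--Whyte and Wortman treated families of $S$-arithmetic groups~\cite{TW,Wortman}. After work of Eskin--Fisher--Whyte and Peng~\cite{EFW,Peng}, a recent preprint of OpenAI proves that the class of virtually polycyclic groups is rigid~\cite{OpenAI}.

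There are also strong results for groups with a locally finite kernel, such as lamplighters~\cite{EFW,GT}. The reduction of Baumslag's group modulo a prime is of this kind. It has a horocyclic product of three trees as a Cayley graph~\cite{BNW}, and its quasi-isometries are described in~\cite{DPT}.

Baumslag's group belongs to neither setting. It is torsion-free, and it contains $\ZZ\wr\ZZ$, which is quasi-isometric to groups that are not virtually solvable~\cite{Dyubina}. Its Dehn function is exponential, while those of its torsion analogues are quadratic~\cite{KR}. We know of no earlier quasi-isometric rigidity theorem for it, or for any finitely presented torsion-free metabelian group of infinite rank.

\subsection{Main results} Call $f\in\ZZ[x_1^{\pm1},x_2^{\pm1}]$ \emph{admissible} if it is irreducible, its Newton polygon is two-dimensional, and it has only finitely many zeros with $|x_1|=|x_2|=1$. Put
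\[
A=\ZZ[x_1^{\pm1},x_2^{\pm1}]/(f),\qquad K=\operatorname{Frac}A,\qquad \Gamma_f=A\rtimes\ZZ^2,
\]
where $m\in\ZZ^2$ acts by the monomial $x^m=x_1^{m_1}x_2^{m_2}$. Baumslag's group is the case $f=1+x_1-x_2$. The third condition follows from the first two if $\Gamma_f$ is finitely presented, see Lemma~\ref{lem:fp}. A \emph{commensuration} is an isomorphism between subgroups of finite index.

\begin{customthm}{A}[Rigidity]\label{thm:rigidity}
Let $f$ be admissible and let $\Lambda$ be a finitely generated group quasi-isometric to $\Gamma_f$. Then $\Lambda$ has a finite normal subgroup $N$ such that $\Lambda/N$ is commensurable with $\Gamma_f$.
\end{customthm}

No algebraic hypothesis is placed on $\Lambda$. Within the family, the large-scale geometry recovers the curve $f=0$ up to isogeny.

\begin{corollary*}[Classification]
For admissible $f$ and $f'$, the groups $\Gamma_f$ and $\Gamma_{f'}$ are quasi-isometric if and only if they are commensurable. In that case, some isomorphism between finite index subgroups of their groups of monomials extends to an isomorphism of the fields that these subgroups generate.
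\end{corollary*}

For instance, the polynomials $1+nx_1+x_1^2-x_2$ with $n\geq3$ give finitely presented groups that have the same Bieri--Strebel invariant and are pairwise not quasi-isometric, see Example~\ref{ex:family}.

Two further theorems carry the proof. To state the first, view $\Gamma_f$ as a group of affine maps of $K$, and let $h\colon\Gamma_f\to\ZZ^2$ be the projection, which we call the \emph{height}. An \emph{$L$-quasi-flat} is a map $\psi\colon\ZZ^2\to\Gamma_f$ with
\[
L^{-1}|z-z'|-2\leq d(\psi(z),\psi(z'))\leq L|z-z'|.
\]
It has \emph{slope} $D$ if $h(\psi(z))=Dz+o(|z|)$. The basic example is the inclusion of $\ZZ^2$, which is the stabilizer of $0\in K$.

\begin{customthm}{B}[Quasi-flats]\label{thm:flats}
Fix an admissible $f$, a constant $L\geq1$, and $D\in\mathrm{GL}_2(\RR)$. There are a finite set $B\subset K$ and a constant $R$ such that, for every $L$-quasi-flat $\psi$ of slope $D$, there is $c\in K$ with the following properties.
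\begin{enumerate}[(i)]
\item $\psi(z)^{-1}c\in B$ for all $z\in\ZZ^2$.
\item Every point of $\ZZ^2$ is within distance $R$ of $h(\psi(\ZZ^2))$.
\item The subgroup $h(\Stab(c))$ has finite index in $\ZZ^2$.
\end{enumerate}
\end{customthm}

Thus $\psi$ stays close to a coset of the abelian group $\Stab(c)$. No rate is assumed in the term $o(|z|)$, yet the bounds do not depend on $\psi$.

The second theorem concerns the locally compact space $\cQ_L(\Gamma_f,\Gamma_{f'})$ of quasi-isometries with constant $L$, defined in Section~\ref{sec:spaces}. Both groups act on it by composition with translations.

\begin{customthm}{C}[Random quasi-isometries]\label{thm:random}
Let $f$ and $f'$ be admissible, and let $\mu$ be a Radon measure on $\cQ_L(\Gamma_f,\Gamma_{f'})$ invariant under both groups. Then $\mu$-almost every quasi-isometry is at finite distance from a commensuration.
\end{customthm}

\subsection{Overview} We describe the three parts of the argument and their antecedents.

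\subsubsection{Quasi-flats as holomorphic functions} Elements of $A$ are functions on the curve $f=0$. Along a quasi-flat, the translation parts converge at a point of the curve as one moves in a direction in which monomials become small. The limit is a holomorphic function $c$. By lifting rays from the height plane to the quasi-flat, we expand $c$ as a power series with integral coefficients in three different monomials. Functions with such expansions form a discrete set. This statement is in the tradition of Fekete and P\'olya~\cite{Fekete,Polya}; see~\cite{BC} for a modern framework. Discreteness makes $c$ rational, and a maximum principle turns control at many points into control at all points.

\subsubsection{Producing a slope} Following Shalom~\cite{Shalom}, we regard the height of a random quasi-isometry as a cocycle in a unitary representation, and extract a slope from its reduced cohomology class. This is also the first step of~\cite{OpenAI}, which uses a vanishing theorem of Cornulier--Tessera~\cite{CT}. Since $A$ has infinite rank, we prove the vanishing we need directly, from the recurrence of $\ZZ^2$.

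\subsubsection{Recovering the algebra} A quasi-isometry that preserves flats induces a map $A\to K'$. We show that it is affine by looking at quadrilaterals of flats, much as Genevois and Tessera do with leaves in lamplighter groups~\cite{GT}. Our tool is the theorem on unit equations, which Schmidt and Ward applied to the same modules in the study of mixing~\cite{SW}. The passage from Theorem~\ref{thm:random} to Theorem~\ref{thm:rigidity} follows Furman's method for measure equivalence~\cite{Furman}.

\subsection{Future directions} We do not prove that \emph{every} quasi-isometry of $\Gamma_f$ is close to a commensuration, although we expect this. Theorem~\ref{thm:rigidity} does not require it. The problem of Farb and Mosher for general metabelian groups also lies beyond this paper. Natural next cases are curves that meet the unit torus in an arc, where our proof of Proposition~\ref{prop:discrete} does not apply, and quotients of rank at least three, where our proof of Proposition~\ref{prop:vanishing} does not apply.

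\subsection{Roadmap} Section~\ref{sec:prelim} sets up the groups, the curves, and the spaces of quasi-isometries, and collects four tools. Section~\ref{sec:flats} proves Theorem~\ref{thm:flats}. Section~\ref{sec:slopes} produces slopes and Section~\ref{sec:algebra} produces commensurations. These three sections can be read independently. Section~\ref{sec:conclusion} combines them.

\subsection{Conventions and terminology} Word metrics are left invariant. On $\ZZ^2$ and $\RR^2$ we use the $\ell^1$ norm. We abbreviate $\Gamma_f$ to $\Gamma$. The objects attached to a second admissible polynomial $f'$ are written $A'$, $K'$, $\Gamma'$, and its monomials are written $y^m$. Heights in both groups are denoted by $h$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The groups and their curves} An element $\gamma=(a,m)$ of $\Gamma$ acts on $K$ by $t\mapsto a+x^mt$. Write $\alpha(\gamma)=a$ and $h(\gamma)=m$. We generate $\Gamma$ by $1\in A$ and the standard basis of $\ZZ^2$, so $h$ is $1$-Lipschitz and $\ZZ^2$ is isometrically embedded. For each $r$ there is a finite set $F_r\subset A$ such that
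\begin{equation}\label{eq:increment}
d(\gamma,\gamma')\leq r\quad\Longrightarrow\quad \alpha(\gamma')-\alpha(\gamma)\in x^{h(\gamma)}F_r .
\end{equation}

Let $V$ be the smooth compactification of the normalization of $\{f=0\}\subset(\CC^\times)^2$. It may be disconnected. Elements of $K$ are meromorphic functions on $V$, and a nonzero one has finitely many zeros. The \emph{punctures} of $V$ are the zeros and poles of $x_1$ and $x_2$. Elements of $A$ are holomorphic away from them.

Each puncture $P$ defines a nonzero linear form $m\mapsto\ord_P(x^m)$, which we extend to $\RR^2$ and denote by $\ord_P$. Each other point $\zeta$ defines the linear form
\[
\ell_\zeta(m)=\log|x^m(\zeta)|.
\]
By admissibility, the set $\Theta=\{\zeta:\ell_\zeta=0\}$ is finite.

If $m\neq0$, then $x^m$ is transcendental over $\QQ$. Otherwise $f$ would divide a polynomial in $x^m$, and its Newton polygon would lie in a line. Hence $x^m$ is nonconstant on every component of $V$, and every nontrivial conjugacy class of $\Gamma$ is infinite. The forms $\ord_P$ span the dual of $\RR^2$ and sum to zero. So for every nonzero $\tau\in\RR^2$ there is a puncture with $\ord_P(\tau)>0$.

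For a linear form $\chi$ on $\RR^2$, let $R_\chi$ be the ring spanned by the monomials $x^m$ with $\chi(m)\geq0$. The \emph{Bieri--Strebel invariant} is the set of $\chi\neq0$ such that $A$ is a finitely generated $R_\chi$-module. By~\cite[Theorem~A]{BS}, the group $A\rtimes\ZZ^2$ is finitely presented if and only if this set contains $\chi$ or $-\chi$ for every $\chi\neq0$. It never contains $\ord_P$, because the order of vanishing at $P$ is unbounded below on $A$.

\begin{lemma}\label{lem:fp}
Suppose $f$ is irreducible with two-dimensional Newton polygon. If $\Gamma_f$ is finitely presented, then $f$ is admissible.
\end{lemma}

\begin{proof}
A zero of $f$ on the unit torus is also a zero of $f(x_1^{-1},x_2^{-1})$. If there are infinitely many, these irreducible polynomials agree up to a unit, so $x^m\mapsto x^{-m}$ is an automorphism of $A$. Then the Bieri--Strebel invariant contains neither $\ord_P$ nor $-\ord_P$.
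\end{proof}

\subsection{Spaces of quasi-isometries}\label{sec:spaces} We use a form of Gromov's topological coupling~\cite{Gromov,Shalom}.

\begin{definition}
For finitely generated groups $\Lambda$ and $G$, let $\cQ_L(\Lambda,G)$ be the set of pairs of $L$-Lipschitz maps $\varphi\colon\Lambda\to G$ and $\bar\varphi\colon G\to\Lambda$ such that both composites move points by at most $L$. We give it the topology of pointwise convergence, and denote a pair by its first entry.
\end{definition}

This space is locally compact, and it is nonempty for large $L$ if the groups are quasi-isometric. The groups act by
\[
(g\varphi\lambda)(\,\cdot\,)=g\,\varphi(\lambda\,\cdot\,),\qquad \overline{g\varphi\lambda}(\,\cdot\,)=\lambda^{-1}\bar\varphi(g^{-1}\,\cdot\,).
\]
The actions commute and each is free. The compact open sets
\[
\cX=\{\varphi(1)=1\},\qquad\bar\cX=\{\bar\varphi(1)=1\}
\]
are fundamental domains for $G$ and $\Lambda$ respectively. The group $\Lambda$ acts on $\cX$ by $\varphi*\lambda=\varphi(\lambda)^{-1}\varphi\lambda$. Restriction to $\cX$ identifies Radon measures invariant under both groups with finite $\Lambda$-invariant measures on $\cX$. Nonzero ones exist if the space is nonempty and $\Lambda$ is amenable. We often use that a Borel set invariant under one of the groups meets all Borel fundamental domains for that group in the same measure.

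Let $\QI(\Gamma)$ be the group of quasi-isometries of $\Gamma$ modulo finite distance. The classes of commensurations form a countable subgroup $\Comm(\Gamma)$. Left translations give a homomorphism $\Gamma\to\Comm(\Gamma)$, which is injective because nontrivial conjugacy classes are infinite.

\subsection{Four tools} The first is a special case of~\cite[Theorem~1.1]{ESS}.

\begin{theorem}[Unit equations]\label{thm:units}
Let $U$ be a finitely generated subgroup of the multiplicative group of a field of characteristic zero. There is a finite set $T\subset U$ with the following property. If $t_1+\dots+t_k=0$ with $k\leq4$ and $t_i\in U$, and no proper nonempty subsum vanishes, then all the ratios $t_i/t_j$ lie in $T$.
\end{theorem}

Write $f=\sum_kf_kx^k$. The next two lemmas concern solutions of the recurrence that $f$ defines.

\begin{lemma}\label{lem:far}
The monomials outside any given finite set generate $A$ as an abelian group.
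\end{lemma}

\begin{proof}
The quotient by the subgroup they generate is finitely generated. If it is nonzero, there are a prime $p$ and a nonzero additive map $\chi\colon A\to\mathbb F_p$ that kills all but finitely many monomials. The nonzero Laurent polynomial $\sum_m\chi(x^m)x^{-m}$ over $\mathbb F_p$ is then annihilated by $f$. This is impossible, since $p$ does not divide $f$.
\end{proof}

\begin{lemma}\label{lem:periodic}
Suppose $t\colon\ZZ^2\to K$ takes finitely many values and $\sum_kf_kx^kt(n+k)=0$ for all $n$. Then $t$ is invariant under a finite index subgroup of $\ZZ^2$.
\end{lemma}

\begin{proof}
The solutions with values in a given finite set form a compact, translation invariant set. It suffices to show that this set is finite. Suppose not. We use a compactness argument of Boyle and Lind~\cite{BL}. There are distinct solutions that agree on arbitrarily large Euclidean balls about $0$. Translate a nearest point of disagreement to $0$, pass to a limit, and subtract. We obtain a finite-valued solution $t$ with $t(0)\neq0$ that vanishes on an open half-plane $\{\langle v,n\rangle<0\}$.

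On the line $\langle v,n\rangle=0$, the recurrence reduces to the terms from the face of the Newton polygon on which $v$ is maximal. If that face is a vertex, then $t(0)=0$, a contradiction. So it is an edge, say with primitive direction $d$. The sequence $j\mapsto t(jd)$ satisfies a recurrence with characteristic polynomial $g(x^dT)$, where $g\in\ZZ[T]$ and $g(0)\neq0$. A two-sided finite-valued solution of such a recurrence is periodic. As ours is nonzero, $g(x^dT)$ vanishes at a root of unity. Then $x^d$ is algebraic, a contradiction.
\end{proof}

The last tool is a form of the Hardy--Littlewood maximal inequality. Given a map $h\colon\ZZ^2\to\ZZ^2$, call a point $p$ of the target \emph{$M$-good} if
\[
\#\{z:|h(z)-p|\leq\rho\}\leq M\rho^2\quad\text{for all }\rho\geq1.
\]

\begin{lemma}\label{lem:maximal}
Let $r\geq1$. If the displayed inequality holds at $p$ for all $\rho\geq r$, then there is a $200M$-good point within distance $r$ of $p$.
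\end{lemma}

\begin{proof}
Otherwise each lattice point $q$ within $r$ of $p$ is the center of a ball, of radius $\rho_q\geq1$, with more than $200M\rho_q^2$ preimages. The hypothesis forces $\rho_q<r$. By the Vitali lemma, there is a disjoint subfamily whose triples cover all these points $q$. There are at least $r^2$ such points, and each triple contains at most $49\rho_q^2$ of them. The subfamily lies in the ball of radius $2r$ about $p$. Hence $r^2\leq49\sum\rho_q^2\leq49\cdot4r^2/200$, which is false.
\end{proof}

\section{Rigidity of quasi-flats}\label{sec:flats}

This section proves Theorem~\ref{thm:flats}. Fix an $L$-quasi-flat $\psi$ of slope $D$ and write $\psi(z)=(a(z),h(z))$. Good points are taken with respect to this map $h$.

\subsection{The limit function} Choose a connected component $\sigma$ of the complement in $\RR^2$ of the lines $\ker\ord_P$. It is an open convex cone. For $d\in\sigma\cap\ZZ^2$, every puncture is a zero or a pole of $x^d$, and which of the two it is does not depend on $d$. Put
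\[
O_d=\{\zeta\in V:|x^d(\zeta)|<1\}.
\]
Let $O$ be the union of these sets, with the punctures removed. Every component of $O_d$ contains a zero of $x^d$. A holomorphic function on $O$ is therefore determined by its restriction to any one set $O\cap O_d$.

\begin{lemma}\label{lem:limit}
There is a holomorphic function $c$ on $O$ with the following property. If $\zeta\in O$ and $z\to\infty$ with $Dz$ in a closed convex cone on which $\ell_\zeta$ is negative away from $0$, then $a(z)(\zeta)\to c(\zeta)$.
\end{lemma}

\begin{proof}
Fix such a cone. Join two of its points $Dz$ and $Dz'$, both far from $0$, by the image of a simple lattice path $(z_i)$ that stays within distance $2$ of the segment from $z$ to $z'$. All the $z_i$ are far from $0$, and $\ell_\zeta(h(z_i))\leq-\epsilon|z_i|$ for some $\epsilon>0$ that is locally uniform in $\zeta$. By~\eqref{eq:increment}, the difference $|a(z)(\zeta)-a(z')(\zeta)|$ is bounded by a constant times a tail of $\sum_{z}e^{-\epsilon|z|}$. So the limit exists locally uniformly. It does not depend on the cone, since any two such cones lie in a third.
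\end{proof}

The group $\Gamma$ acts by affine maps on holomorphic functions on $O$. Define
\[
b(z)=\psi(z)^{-1}c=x^{-h(z)}(c-a(z)).
\]
We must show that these functions lie in a fixed finite subset of $K$.

\subsection{Integral expansions are discrete} Let $d_-,d_0,d_+\in\sigma\cap\ZZ^2$, where $d_\pm$ are linearly independent and $d_0$ is a combination of them with positive coefficients. Put $t=x^{d_0}$ and $W=O_{d_-}\cup O_{d_0}\cup O_{d_+}$. Let $\mathcal H$ be the additive group of holomorphic functions on $W$ whose restriction to $O_{d_0}$ is a locally uniform limit of elements of $K$ that are integral over $\ZZ[t]$.

\begin{proposition}\label{prop:discrete}
Every locally bounded subset of $\mathcal H$ is finite.
\end{proposition}

\begin{proof}
Let $n=[K:\QQ(t)]$. By Montel's theorem, it is enough to find a compact set $E\subset W$ such that no nonzero $u\in\mathcal H$ has $\sup_E|u|<1/n$.

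We first choose $E$. Take $\eta>0$ with $\ord_P(d_0)\geq\eta\ord_P(d_\pm)$ at every zero $P$ of $t$. As $\Theta$ is finite, there is a closed arc $I$ of the unit circle that misses $t(\Theta)$. Let $\iota>0$ be its normalized length. If $t(\zeta)\in I$, then $\ell_\zeta(d_0)=0$ and $\ell_\zeta\neq0$, so one of $\ell_\zeta(d_\pm)$ is negative. By compactness there is $\rho<1$ such that, for all $s<1$ close enough to $1$,
\begin{equation}\label{eq:arc}
t(\zeta)\in sI\quad\Longrightarrow\quad\min\left(|x^{d_-}(\zeta)|,|x^{d_+}(\zeta)|\right)\leq\rho^2 .
\end{equation}
Fix such an $s$ with $\log s\geq\iota\eta\log\rho$, and put
\[
E=\{|t|\leq s\}\cup\{|x^{d_-}|\leq\rho\}\cup\{|x^{d_+}|\leq\rho\}.
\]

Let $u\in\mathcal H$ be nonzero, with $\epsilon=\sup_E|u|<1/n$. For $|w|<1$ and $1\leq j\leq n$, let $e_j(w)$ be the $j$th elementary symmetric function of the values of $u$ on the fiber $t=w$, counted with multiplicity. For an element integral over $\ZZ[t]$, these functions lie in $\ZZ[w]$. Passing to the limit, $e_j$ is holomorphic on the unit disc and has integer Taylor coefficients. The $e_j$ are not all zero, because every component of $W$ meets $O_{d_0}$. Put
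\[
\lambda=\min_j\frac{\ord_0e_j}{j}.
\]

The equation $u^n-e_1(t)u^{n-1}+\dots\pm e_n(t)=0$ shows that $\ord_Pu\geq\lambda\ord_Pt$ at each zero $P$ of $t$. Hence $\log|u|-\eta\lambda\log|x^{d_\pm}|$ is subharmonic on $O_{d_\pm}$. The maximum principle on $\{|x^{d_\pm}|\leq\rho\}$ gives
\[
|u|\leq\epsilon\rho^{\eta\lambda}\quad\text{on }\{|x^{d_\pm}|\leq\rho^2\}.
\]
Choose $j$ with $\ord_0e_j=j\lambda$. Since $\binom nj\epsilon^j<1$, we have $|e_j|<1$ on the circle $|w|=s$, and by~\eqref{eq:arc} we have $|e_j|<\rho^{j\eta\lambda}$ on $sI$. The first nonzero Taylor coefficient of $e_j$ is an integer, so Jensen's formula gives
\[
j\lambda\log s\leq\int_0^1\log|e_j(se^{2\pi i\theta})|\,d\theta<\iota j\eta\lambda\log\rho\leq j\lambda\log s .
\]
This is a contradiction.
\end{proof}

\subsection{Lifting rays} Divide each unit square of $\RR^2$ into two triangles by parallel diagonals, and extend $h$ affinely over the triangles to a map $H\colon\RR^2\to\RR^2$. It is $L$-Lipschitz and $H(z)=Dz+o(|z|)$. In particular it is proper and has degree $\pm1$.

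The map $H$ may fold, so a ray in the target need not lift from a given starting point. A parity count gives enough lifts.

\begin{proposition}\label{prop:good}
For each $M$ there is a finite set $B_M$ of holomorphic functions on $O$, depending only on $f$, $L$, and $M$, with the following property. For every $M$-good point $p$ there is $z_p\in\ZZ^2$ with
\[
|h(z_p)-p|\leq2L+1\quad\text{and}\quad b(z_p)\in B_M .
\]
\end{proposition}

\begin{proof}
Choose $\tilde p\in\RR^2$ within distance $1$ of $p$ that lies on no line of rational direction through a lattice point. Then $H^{-1}(\tilde p)$ consists of interior points of triangles on which $H$ is injective. Its cardinality is odd. By goodness it is at most $N=\lceil6M(2L+1)^2\rceil$.

Fix, depending only on $\sigma$ and $N$, a set of $2N+1$ pairwise nonproportional vectors in $\sigma\cap\ZZ^2$. For each such $d$, the ray $\tilde p+[0,\infty)d$ lies on a line with no lattice points. Its preimage under $H$ is therefore a properly embedded $1$-manifold with boundary $H^{-1}(\tilde p)$, and meets each triangle in at most one segment. The compact components account for an even number of boundary points, so some component is a half-line.

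By the pigeonhole principle, one point of $H^{-1}(\tilde p)$ is the endpoint of such a half-line for three of the vectors. Label them $d_-,d_0,d_+$ with $d_0$ in the middle. Let $z_p$ be a vertex of the triangle containing this point. Then $|h(z_p)-p|\leq2L+1$.

Let $d$ be one of the three vectors. Its half-line passes through distinct triangles $T_0,T_1,\dots$. Put $z_0=z_p$, and for $i\geq1$ let $z_i$ be a common vertex of $T_{i-1}$ and $T_i$. Then
\[
h(z_i)-h(z_p)=n_id+O(1)
\]
for integers $n_i\geq0$. By goodness, each value $n$ occurs for $O((1+n)^2)$ indices $i$. The implied constants depend only on $f$, $L$, and $M$. Thus $n_i\to\infty$, and Lemma~\ref{lem:limit} gives $a(z_i)\to c$ on $O\cap O_d$. Summing the increments $a(z_{i+1})-a(z_i)$ and using~\eqref{eq:increment}, we find
\begin{equation}\label{eq:expansion}
b(z_p)=\sum_{n\geq0}\beta_nx^{nd}\quad\text{on }O\cap O_d ,
\end{equation}
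where $\beta_n$ is a sum of $O((1+n)^2)$ elements of a finite set $F\subset A$ that depends only on $f$, $L$, and $M$.

Every puncture is a zero or a pole of $t=x^{d_0}$. So there is an integer $k\geq1$ such that all elements of $kt^kF$ are integral over $\ZZ[t]$. These elements have poles only at poles of $t$, and are therefore bounded on each $O_d$. By~\eqref{eq:expansion}, the function $u=kt^kb(z_p)$ extends holomorphically to $W$, belongs to $\mathcal H$, and satisfies
\[
|u|=O\left((1-|x^d|)^{-3}\right)\quad\text{on }O_d,\qquad d\in\{d_-,d_0,d_+\}.
\]
Proposition~\ref{prop:discrete} leaves finitely many possibilities for $u$. There are finitely many triples, and $u$ determines $b(z_p)$.
\end{proof}

\subsection{Stabilizers} Write $\delta_M(v)$ for the distance from $v\in\RR^2$ to the set of $M$-good points. Fix $\epsilon>0$. If $|p|$ is large and $\rho\geq\epsilon|p|$, then $|h(z)-p|\leq\rho$ implies $|Dz-p|\leq2\rho$. Lemma~\ref{lem:maximal} therefore gives a constant $M_1$, depending only on $D$, such that
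\begin{equation}\label{eq:sublinear}
\delta_M(v)=o(|v|)\quad\text{for all }M\geq M_1 .
\end{equation}
From now on $M\geq M_1$.

No nontrivial translation fixes a function, so $h$ is injective on stabilizers. Put $\kappa_0=L\|D^{-1}\|$, and write $|\gamma|$ for word length. Call $\beta\in K$ \emph{short} if $h(\Stab(\beta))$ has finite index in $\ZZ^2$ and
\[
\lim_{n\to\infty}|\gamma^n|/n\leq\kappa_0|h(\gamma)|\quad\text{for all }\gamma\in\Stab(\beta).
\]
The set of short elements is $\Gamma$-invariant.

\begin{lemma}\label{lem:short}
The function $c$ is a short element of $K$.
\end{lemma}

\begin{proof}
Put $\Delta=\Stab(c)$. If $b(z)=b(z')$, then $\psi(z')\psi(z)^{-1}\in\Delta$. By Proposition~\ref{prop:good}, the elements $\psi(z_p)$ lie in finitely many cosets $\Delta g$. So the good points lie within bounded distance of $h(\Delta)$, and~\eqref{eq:sublinear} shows that $h(\Delta)$ has finite index. A nontrivial element $(a,m)\in\Delta$ gives $c=a/(1-x^m)\in K$.

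Let $\gamma\in\Delta$. Choose good points $p_n=nh(\gamma)+o(n)$. Then $\psi(z_{p_n})$ is within bounded distance of an element of $\Delta$ of height $nh(\gamma)+o(n)$. As $h$ identifies $\Delta$ with a lattice, that element is within $o(n)$ of $\gamma^n$. Also $z_{p_n}=nD^{-1}h(\gamma)+o(n)$. Hence
\[
|\gamma^n|\leq L|z_{p_n}|+o(n)\leq n\kappa_0|h(\gamma)|+o(n).\qedhere
\]
\end{proof}

This proves part (iii) of Theorem~\ref{thm:flats}. All the $b(z)$ are short, so we discard from $B_M$ everything that is not a short element of $K$. The resulting set depends only on $f$, $L$, $D$, and $M$.

Below, constants $\kappa_i$ depend only on $L$ and $D$. Constants $C_M$ and $C'_M$ may also depend on $f$ and $M$, but not on $\psi$. The point of the next lemma is that $\kappa_1$ does not depend on $M$.

\begin{lemma}\label{lem:section}
For all $M$-good points $p$ and $p'$, we have $|z_p-z_{p'}|\leq\kappa_1|p-p'|+C_M$.
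\end{lemma}

\begin{proof}
Let $\beta$ be short. For a suitable large $N$, there are $\gamma_1,\gamma_2\in\Stab(\beta)$ of heights $(N,0)$ and $(0,N)$ and of length at most $(\kappa_0+1)N$. They generate a subgroup of finite index. It follows that
\[
|\gamma|\leq(\kappa_0+1)|h(\gamma)|+O_\beta(1)\quad\text{for }\gamma\in\Stab(\beta).
\]
The elements of $\Gamma$ that carry a point of $B_M$ to a point of $B_M$ form finitely many cosets of such stabilizers. They satisfy the same estimate, with an additive constant depending on $B_M$. Apply this to $\psi(z_p)^{-1}\psi(z_{p'})$, which carries $b(z_{p'})$ to $b(z_p)$. The lemma follows with $\kappa_1=L(\kappa_0+1)$.
\end{proof}

\subsection{A maximum principle} It remains to show that good points are uniformly dense. Define $S\colon\RR^2\to\RR^2$ by the coordinates
\[
S_i(v)=\inf_{p}\left((z_p)_i+\kappa_1|v-p|\right),
\]
where $p$ runs over the $M$-good points. By Lemma~\ref{lem:section}, the map $S$ is $2\kappa_1$-Lipschitz and $|S(p)-z_p|\leq2C_M$. Hence, with $\kappa_2=2L\kappa_1+1$,
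\begin{equation}\label{eq:almost-section}
|H(S(v))-v|\leq\kappa_2\delta_M(v)+C'_M .
\end{equation}
Together with~\eqref{eq:sublinear}, this gives $S(v)=D^{-1}v+o(|v|)$. So $S$ is proper of degree $\pm1$, and is surjective.

\begin{proposition}\label{prop:dense}
If $M$ is large enough in terms of $L$ and $D$, then $\delta_M\leq\max(C'_M,4)$ everywhere.
\end{proposition}

\begin{proof}
Suppose the bound fails at $v_0$. By~\eqref{eq:sublinear}, the function $\delta_M(v)-|v-v_0|/2\kappa_2$ attains its maximum at some $v_1$. Put $r=\delta_M(v_1)$. Then $r>\max(C'_M,4)$, and
\[
\delta_M(v)\leq r+|v-v_1|/2\kappa_2\quad\text{for all }v.
\]
Choose a lattice point $p$ within distance $1$ of $v_1$. Let $\rho\geq r/2$ and suppose $|h(z)-p|\leq\rho$. Write $z=S(v)$. By~\eqref{eq:almost-section},
\[
|v-v_1|\leq\kappa_2r+\tfrac12|v-v_1|+r+\rho+1 .
\]
Thus $|v-v_1|\leq(4\kappa_2+8)\rho$, and $z$ lies within $2\kappa_1(4\kappa_2+8)\rho$ of $S(v_1)$. The number of such $z$ is at most $\kappa_3\rho^2$. If $M\geq200\kappa_3$, Lemma~\ref{lem:maximal} gives an $M$-good point within $r/2$ of $p$. Then $r\leq r/2+1$, which is false.
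\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flats}]
Fix $M$ as in Proposition~\ref{prop:dense}. Part (ii) follows from that proposition and Proposition~\ref{prop:good}, and part (iii) is Lemma~\ref{lem:short}. Each $z\in\ZZ^2$ is of the form $S(v)$, so it lies within a distance of some $z_p$ that is bounded independently of $\psi$. Then $b(z)=\psi(z)^{-1}\psi(z_p)b(z_p)$ lies in the image of $B_M$ under a fixed ball of $\Gamma$. Take $B$ to be this image.
\end{proof}

\section{Slopes of random quasi-isometries}\label{sec:slopes}

Throughout this section, $\mu$ is an invariant Radon measure on $\cQ=\cQ_L(\Gamma,\Gamma')$ whose restriction to $\cX$ is an ergodic probability measure. Let $\pi$ be the representation of $\Gamma$ on $L^2(\cX;\CC^2)$ given by $(\pi(\gamma)u)(\varphi)=u(\varphi*\gamma)$. The bounded functions
\[
\beta(\gamma)\colon\varphi\mapsto h(\varphi(\gamma))
\]
form a cocycle: $\beta(\gamma\gamma')=\beta(\gamma)+\pi(\gamma)\beta(\gamma')$. We show that, up to a limit of coboundaries, it is an invertible linear function of the height. Limits of cocycles are taken pointwise on $\Gamma$.

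\subsection{Translations have no drift} For $e\in A$, Birkhoff's theorem shows that
\[
\tau_e(\varphi)=\lim_{n\to\infty}h(\varphi(ne,0))/n
\]
exists for almost every $\varphi\in\cQ$. It is invariant under $\Gamma'$.

\begin{proposition}\label{prop:drift}
For every $e\in A$, we have $\tau_e=0$ almost everywhere.
\end{proposition}

\begin{proof}
Suppose not. Then there is a puncture $P$ of the curve of $f'$ for which
\[
Y=\{\varphi:\ord_P\tau_e(\varphi)>0\text{ for some }e\in A\}
\]
has positive measure. Let $K'_P$ be the completion of $K'$ at $P$. When $\ord_P\tau_e(\varphi)>0$, the limit
\[
c_e(\varphi)=\lim_{n\to\infty}\alpha(\varphi(ne,0))\in K'_P
\]
exists by~\eqref{eq:increment}, and $c_e(\gamma'\varphi)=\gamma'c_e(\varphi)$ for $\gamma'\in\Gamma'$. If $\gamma\in\Gamma$ has height $m$, then $\gamma\cdot(ne,0)=(nx^me,0)\cdot\gamma$ is within $|\gamma|$ of $(nx^me,0)$. Therefore
\begin{equation}\label{eq:normal}
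\tau_e(\varphi\gamma)=\tau_{x^me}(\varphi),\qquad c_e(\varphi\gamma)=c_{x^me}(\varphi).
\end{equation}
In particular $Y$ is invariant under both groups, and each $c_e$ is invariant under $A$.

We claim that $c_e=c_{e'}$ almost everywhere that both are defined. On the set where they are defined and differ, put $v=\ord_P(c_e-c_{e'})$. For $\varphi\in\cX$ in this set,
\[
v(\varphi*(ne,0))=v(\varphi)-\ord_Ph(\varphi(ne,0))\longrightarrow-\infty .
\]
By Poincar\'e recurrence, the set is null.

So the $c_e$ glue to a measurable map $Y\to K'_P$. It is $\Gamma'$-equivariant, and by~\eqref{eq:normal} it is $\Gamma$-invariant. The image of $\mu|_{Y\cap\bar\cX}$ is then a nonzero finite $\Gamma'$-invariant measure on $K'_P$. Invariance under a monomial of positive order forces this measure to be concentrated at $0$. It is then not invariant under translation by $1$, a contradiction.
\end{proof}

\subsection{Vanishing of reduced cohomology} The following statement uses that the quotient has rank two. Its proof averages over paths drawn from P\'olya's urn, a device used for transience estimates by Levin and Peres~\cite{LP}.

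\begin{proposition}\label{prop:vanishing}
Let $\varpi$ be a unitary representation of $\Gamma$ on a separable Hilbert space, with no nonzero $A$-invariant vectors. Then every cocycle $b$ for $\varpi$ is a limit of coboundaries.
\end{proposition}

\begin{proof}
Write the space as a direct integral over the nontrivial characters $\chi$ of $A$, with $a\in A$ acting by $\chi(a)$. The representation extends to all measurable sections. An element $m\in\ZZ^2$ carries sections supported on a set $E$ to sections supported on $mE$, where $(m\chi)(a)=\chi(x^{-m}a)$.

The positive function $\sup_n|\chi(x^n)-1|$ is $\ZZ^2$-invariant. It suffices to treat separately the summands on which it lies in a given dyadic interval. So we may fix $\epsilon>0$ and assume that
\[
\Sigma(\chi)=\{n\in\ZZ^2:|\chi(x^n)-1|>\epsilon\}
\]
is always nonempty. Note that $\Sigma(m\chi)=\Sigma(\chi)+m$. Let $E_n$ be the set of $\chi$ for which $n$ is lexicographically first among the elements of $\Sigma(\chi)$ of least norm. These sets partition the characters under consideration.

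Define a measurable section $\xi$ by $(\chi(x^n)-1)\xi=b(x^n)$ on $E_n$. Then $w(n)=\|1_{E_n}\xi\|$ is finite. Since $A$ is abelian, $(\chi(x^n)-1)b(a)=(\chi(a)-1)b(x^n)$, so $b(a)=\varpi(a)\xi-\xi$ for all $a\in A$. A cocycle that vanishes on the normal subgroup $A$ takes values in the $A$-invariant sections, which are zero. Hence
\[
b(\gamma)=\varpi(\gamma)\xi-\xi\quad\text{for all }\gamma\in\Gamma .
\]

\noindent\textbf{Claim.} We have $\sum_{|n|=r}w(n)^2=O(r\log r)$ as $r\to\infty$.

\noindent\emph{Proof.} Let $s\in\ZZ^2$ be a unit vector with $|n-s|=|n|-1$. If $\chi\in E_n$, then the elements of least norm in $\Sigma(\chi)-s$ include $n-s$, and all come from elements of least norm in $\Sigma(\chi)$. Thus $(-s)E_n\subset E_{n-s}$. From $\xi=\varpi(s)\xi-b(s)$ we get
\[
w(n)\leq w(n-s)+g(n),\qquad g(n)=\max_{|s|=1}\|1_{E_n}b(s)\|,
\]
and $g$ is square summable. In the first quadrant, take the random path from $0$ that steps from $(i,j)$ to $(i+1,j)$ with probability $(i+1)/(i+j+2)$, and otherwise to $(i,j+1)$. After $r$ steps it is uniformly distributed on the $r+1$ points of norm $r$. Sum the inequality along the path, and apply the inequalities of Minkowski and Cauchy--Schwarz. The root mean square of $w$ over these $r+1$ points is at most
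\[
w(0)+\sum_{j=1}^r\Big(\frac1{j+1}\sum_{|n|=j}g(n)^2\Big)^{1/2}=O\big(\sqrt{\log r}\big).
\]
The other quadrants are treated in the same way. This proves the claim.

Since $\sum1/(r\log r)$ diverges, there are finitely supported functions $\theta_k\colon\ZZ_{\geq0}\to[0,1]$, equal to $1$ on $[0,k]$, with
\[
\sum_{r\geq2}(\theta_k(r+1)-\theta_k(r))^2\,r\log r\longrightarrow0 .
\]
Put $N(\chi)=|n|$ on $E_n$. The sections $\xi_k=\theta_k(N)\xi$ are square integrable. For $a\in A$, we have $\varpi(a)\xi_k-\xi_k=\theta_k(N)b(a)\to b(a)$. For a unit vector $s$, put $N'(\chi)=N((-s)\chi)$, so $|N'-N|\leq1$. Then
\[
\varpi(s)\xi_k-\xi_k=\theta_k(N')b(s)+(\theta_k(N')-\theta_k(N))\xi .
\]
The first term tends to $b(s)$, and the second tends to $0$ by the claim. Convergence on generators gives convergence on $\Gamma$.
\end{proof}

\subsection{The slope} We now combine the two propositions.

\begin{proposition}\label{prop:slope}
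There is $D\in\mathrm{GL}_2(\RR)$ such that, for almost every $\varphi\in\cQ$ and every $a\in A$, the map $z\mapsto\varphi(a,z)$ is an $L$-quasi-flat of slope $D$.
\end{proposition}

\begin{proof}
Split $L^2(\cX;\CC^2)$ into the constants, the $A$-invariant functions of mean zero, and the orthogonal complement of the $A$-invariant functions. On the last summand, $\beta$ is a limit of coboundaries by Proposition~\ref{prop:vanishing}.

For $e\in A$, the $A$-invariant component of $\beta(e)$ equals that of $\beta(ne)/n$. It vanishes by Proposition~\ref{prop:drift}. So the first two components of $\beta$ factor through $\ZZ^2$. The constant one is $D\circ h$ for a real matrix $D$. Call the second $\beta_0$. By ergodicity, its summand has no nonzero $\ZZ^2$-invariant vectors. Let $\xi_k$ be minus the average of $\beta_0(n)$ over $n\in[0,k)^2$. Then $\beta_0(m)-(\pi(m)\xi_k-\xi_k)$ is the average of $\pi(n)\beta_0(m)$, which tends to $0$ by the mean ergodic theorem. We conclude that
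\begin{equation}\label{eq:class}
\beta-D\circ h\ \text{ is a limit of coboundaries.}
\end{equation}

For $m\in\ZZ^2$, it follows that the projection of $\beta(m)$ to the $\pi(m)$-invariant functions is the constant $Dm$. Birkhoff's theorem gives $h(\varphi(0,km))/k\to Dm$ almost everywhere. This holds in every rational direction and $h\circ\varphi$ is Lipschitz, so $h(\varphi(0,z))=Dz+o(|z|)$. By invariance of $\mu$, the same is true of $\varphi(a,z)$ for every $a$. The quasi-flat inequalities follow from the definition of $\cQ$.

Suppose that $D$ is singular, and take a linear form $\lambda\neq0$ with $\lambda\circ D=0$. By~\eqref{eq:class}, the cocycle $\lambda\circ\beta$ is a limit of the coboundaries of bounded real functions $u_k$ on $\cX$. Define locally bounded functions on $\cQ$ by
\[
U_k(\varphi)=\lambda(h(\varphi(1)))-u_k(\varphi(1)^{-1}\varphi).
\]
Then $U_k(\gamma'\varphi)=U_k(\varphi)+\lambda(h(\gamma'))$ for $\gamma'\in\Gamma'$. For fixed $\gamma\in\Gamma$, the function $U_k(\varphi\gamma)-U_k(\varphi)$ is $\Gamma'$-invariant and tends to $0$ in $L^2(\cX)$. So it tends to $0$ in $L^1$ on compact sets.

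Choose $\gamma'$ with $\lambda(h(\gamma'))\neq0$. Both $\bar\cX$ and $\gamma'\bar\cX$ are compact open fundamental domains for $\Gamma$. So there are a finite partition $\bar\cX=\bigsqcup Y_i$ and elements $\gamma_i\in\Gamma$ with $\gamma'\bar\cX=\bigsqcup Y_i\gamma_i$. Then
\[
\lambda(h(\gamma'))\,\mu(\bar\cX)=\int_{\gamma'\bar\cX}U_k\,d\mu-\int_{\bar\cX}U_k\,d\mu=\sum_i\int_{Y_i}\left(U_k(\varphi\gamma_i)-U_k(\varphi)\right)d\mu\longrightarrow0 .
\]
This contradicts $\mu(\bar\cX)>0$.
\end{proof}

\section{From flats to commensurations}\label{sec:algebra}

\subsection{The statement} There is no measure in this section. Fix $\varphi\in\cQ_L(\Gamma,\Gamma')$ and write $h(a,m)$ for $h(\varphi(a,m))$.

\begin{proposition}\label{prop:algebra}
Suppose there are a finite set $B\subset K'$, a constant $R$, and a map $c\colon A\to K'$ such that, for every $a\in A$, the map $z\mapsto\varphi(a,z)$ and the point $c(a)$ satisfy (i), (ii), and (iii) of Theorem~\ref{thm:flats}. Then $\varphi$ is at finite distance from a commensuration. Moreover, there is an isomorphism $J$ between finite index subgroups of $\ZZ^2$ such that $x^m\mapsto y^{Jm}$ extends to an isomorphism of the fields generated by these monomials.
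\end{proposition}

The proof occupies the rest of the section. All bounds and finite sets below are independent of $a$ and $m$. We may assume that every element of $B$ is of the form $\varphi(a,m)^{-1}c(a)$.

An element of $\Gamma'$ is determined by its height and the image of one point. Hence
\begin{equation}\label{eq:finite}
\{\gamma\in\Gamma':|h(\gamma)|\leq r,\ \gamma B\cap B\neq\emptyset\}\ \text{ is finite for every }r.
\end{equation}
Applying this to $\varphi(a,m)^{-1}\varphi(a,m')$ shows that
\begin{equation}\label{eq:proper}
|h(a,m)-h(a,m')|\to\infty\ \text{ as }|m-m'|\to\infty,\ \text{ uniformly in }a.
\end{equation}
The points $(a,m)$ and $(a+x^m,m)$ are adjacent in $\Gamma$. So there is a finite symmetric set $E\subset K'$ with
\begin{equation}\label{eq:local}
c(a+x^m)-c(a)\in y^{h(a,m)}E,\qquad|h(a+x^m,m)-h(a,m)|\leq L .
\end{equation}

\subsection{Additivity} Put $\theta(a)=c(a)-c(0)$.

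\begin{lemma}
The map $\theta\colon A\to K'$ is additive.
\end{lemma}

\begin{proof}
Consider the four differences around a quadrilateral:
\begin{align*}
t_1&=c(a+x^m)-c(a),&t_2&=c(a+x^m+x^{m'})-c(a+x^m),\\
t_3&=c(a+x^{m'})-c(a+x^m+x^{m'}),&t_4&=c(a)-c(a+x^{m'}).
\end{align*}
They sum to zero. The nonzero ones lie in the group $U$ generated by the monomials and $E\setminus\{0\}$. Let $T$ be the finite set given by Theorem~\ref{thm:units}.

Two cyclically consecutive terms share a vertex $a'$ of the quadrilateral. By~\eqref{eq:local}, they lie in $y^{h(a',m)}E_1$ and $y^{h(a',m')}E_1$, in some order, for a fixed finite set $E_1$. By~\eqref{eq:proper} there is $r$ such that, when $|m-m'|\geq r$, the ratio of two nonzero consecutive terms is never in $T$.

Assume $|m-m'|\geq r$, and partition the nonzero terms into minimal vanishing subsums. No subsum contains two consecutive terms, so $t_1+t_3=0$. In other words, the function $a\mapsto c(a+x^m)-c(a)$ is invariant under translation by $x^{m'}$. By Lemma~\ref{lem:far}, it is constant. The monomials generate $A$, so $\theta$ is additive.
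\end{proof}

In particular,~\eqref{eq:local} becomes
\begin{equation}\label{eq:theta}
\theta(x^m)\in y^{h(a,m)}E\quad\text{for all }a\text{ and }m.
\end{equation}

\subsection{Bijectivity} Write $A_\QQ=A\otimes\QQ\subset K$, and extend $\theta$ linearly to $A_\QQ$.

\begin{lemma}\label{lem:bijective}
The map $\theta$ is an isomorphism $A_\QQ\to A'_\QQ$, and $A\cap\theta^{-1}(A')$ has finite index in $A$. There is a finite set $E_2\subset A_\QQ$ such that
\begin{equation}\label{eq:inverse}
|h(0,m)-n|\leq R\quad\Longrightarrow\quad\theta^{-1}(y^n)\in x^mE_2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $e\in A$ and $\theta(e)=0$. For each integer $k$, use (ii) to choose $m_k$ with $|h(0,m_k)-h(ke,0)|\leq R$. Since $c(ke)=c(0)$, the elements $\varphi(0,m_k)^{-1}\varphi(ke,0)$ lie in a finite set by~\eqref{eq:finite}. So do the elements $(0,m_k)^{-1}(ke,0)=(kx^{-m_k}e,-m_k)$. This forces $e=0$.

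By (iii), the $\Gamma'$-orbit of each point of $B$ is a finite union of cosets of $A'$. As $c(A)\subset\Gamma'B$, the image of $\theta(A)$ in $K'/A'$ is finite. This gives the finite index statement and the inclusion $\theta(A_\QQ)\subset A'_\QQ$.

Now let $|h(0,m)-n|\leq R$ and put $e=y^{n-h(0,m)}$. Let $B_1$ be the image of $B$ under the ball of radius $L$ in $\Gamma'$. For $0\leq k\leq\#B_1$, consider
\[
g_k=\bar\varphi\big(\varphi(0,m)\cdot(ke,0)\big).
\]
It is at bounded distance from $(0,m)$, so $\alpha(g_k)=x^ma_k$ with $a_k$ in a fixed finite set. Also $\varphi(g_k)$ is within $L$ of $\varphi(0,m)\cdot(ke,0)$. By (i),
\[
c(x^ma_k)=\varphi(0,m)(ke+\beta_k)\quad\text{for some }\beta_k\in B_1 .
\]
Choose $k\neq l$ with $\beta_k=\beta_l$. Subtracting gives $\theta(x^m(a_k-a_l))=(k-l)y^n$. This proves~\eqref{eq:inverse}. By (ii), every $n$ arises in this way, so $\theta$ is surjective.
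\end{proof}

\subsection{Equivariance} We transport multiplication by monomials across $\theta$.

\begin{lemma}\label{lem:equivariant}
There is an isomorphism $J\colon N\to N'$ between finite index subgroups of $\ZZ^2$ such that $\theta(x^ma)=y^{Jm}\theta(a)$ for all $m\in N$ and $a\in A_\QQ$.
\end{lemma}

\begin{proof}
For $i=1,2$, let $T_i=\theta\circ x_i\circ\theta^{-1}$, a linear operator on $A'_\QQ$. By~\eqref{eq:inverse} and~\eqref{eq:theta}, the function
\[
t_i(n)=y^{-n}T_i(y^n)
\]
takes finitely many values. Since $T_i(y^nf')=0$, it satisfies the recurrence of Lemma~\ref{lem:periodic} for $f'$. So $t_1$ and $t_2$ are invariant under a finite index subgroup $N'$. This says that multiplication by $y^n$ commutes with $T_1$ and $T_2$ for $n\in N'$.

The bijection $\theta^{-1}\circ y^n\circ\theta$ of $A_\QQ$ therefore commutes with $x_1$ and $x_2$. It is multiplication by a unit $\upsilon(n)$, and $\upsilon\colon N'\to A_\QQ^\times$ is an injective homomorphism. For every $k$, the element $\upsilon(n)^k\theta^{-1}(1)=\theta^{-1}(y^{kn})$ is a monomial times an element of $E_2$. Two values of $k$ use the same element of $E_2$, so a positive power of $\upsilon(n)$ is a monomial. After shrinking $N'$, the image of $\upsilon$ consists of monomials. Their exponents form a finite index subgroup $N$, and we take $J$ to be the inverse map.
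\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
By Lemma~\ref{lem:equivariant} and the injectivity of $\theta$, the monomials $x^m$ and $y^{Jm}$, for $m\in N$, satisfy the same linear relations over $\QQ$. This gives the isomorphism of fields.

By (iii), we may shrink $N$ so that $(1-y^{Jm})c(0)\in A'$ for all $m\in N$. Put $\Gamma_0=(A\cap\theta^{-1}(A'))\rtimes N$, a finite index subgroup of $\Gamma$. Conjugation by the affine bijection $a\mapsto c(0)+\theta(a)$ gives an injective homomorphism
\[
\rho\colon\Gamma_0\to\Gamma',\qquad\rho(a,m)=\left(\theta(a)+(1-y^{Jm})c(0),\ Jm\right).
\]
We have $\rho(a,m)c(0)=c(a)$, so $\rho(a,m)^{-1}\varphi(a,m)$ carries a point of $B$ to $c(0)$. Its height $h(a,m)-Jm$ is bounded, because $y^{Jm}\theta(1)\in y^{h(a,m)}E$ by~\eqref{eq:theta} and $\theta(1)\neq0$. These elements therefore form a finite set, and $\rho$ is at finite distance from $\varphi$ on $\Gamma_0$. The image of $\rho$ is then coarsely dense in $\Gamma'$, so it has finite index.
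\end{proof}

\section{Completing the proofs}\label{sec:conclusion}

\subsection{Random quasi-isometries and classification}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
There are countably many commensurations, so the maps at finite distance from one form a Borel set. By the ergodic decomposition, we may assume that $\mu|_\cX$ is an ergodic probability measure. Let $D$ be given by Proposition~\ref{prop:slope}, and let $B$ and $R$ be given by Theorem~\ref{thm:flats} for $f'$, $L$, and $D$. Almost every $\varphi$ then satisfies the hypothesis of Proposition~\ref{prop:algebra}.
\end{proof}

\begin{proof}[Proof of the classification corollary]
Commensurable groups are quasi-isometric. Conversely, if $\Gamma$ and $\Gamma'$ are quasi-isometric, then $\cQ_L(\Gamma,\Gamma')$ is nonempty for some $L$. It carries an ergodic invariant measure, since $\Gamma$ is amenable. As in the preceding proof, some $\varphi$ satisfies the hypothesis of Proposition~\ref{prop:algebra}, which gives both conclusions.
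\end{proof}

\begin{example}\label{ex:family}
For $n\geq3$, let $f=1+nx_1+x_1^2-x_2$. Then $K=\QQ(t)$, with $x_1=t$ and $x_2=t^2+nt+1$. The punctures are $0$, $\infty$, and two irrational numbers $\omega^{\pm1}$ with $|\omega|>1$.

The Newton polygon is a triangle whose vertices have coefficients $\pm1$. If a linear form $\chi$ attains its minimum on the triangle at a single vertex, then $1$ is an integer combination of monomials on which $\chi$ is positive, so $A=R_\chi\cdot1$. The remaining $\chi$ lie on the rays through $(1,0)$, $(0,1)$, and $(-1,-2)$, which come from the punctures. Thus the Bieri--Strebel invariant is independent of $n$. No two of the three rays are opposite, so $\Gamma_f$ is finitely presented and $f$ is admissible.

Every finite index group of monomials generates $\QQ(t)$. Indeed, it contains $x_1^k$ and $x_2^k$ for some $k\geq1$, so over $\CC$ it generates a field $\CC(t^j)$ containing $x_2^k$. The set $\{\omega,\omega^{-1}\}$ is then stable under the $j$th roots of unity, which forces $j=1$.

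Suppose the groups for $n$ and $n'$ are quasi-isometric. The corollary gives a M\"obius transformation over $\QQ$ that matches their punctures. It preserves the rational punctures $\{0,\infty\}$, so it has the form $t\mapsto qt^{\pm1}$. It therefore preserves the ratio of the other two punctures up to inversion. Since $\omega^2+\omega^{-2}=n^2-2$, we get $n=n'$.
\end{example}

\subsection{Rigidity} To treat an arbitrary group, we compose one random quasi-isometry with the inverse of another, as in~\cite{Furman}.

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Amenability is invariant under quasi-isometry, so for some $L$ there is a nonzero invariant Radon measure $\mu$ on $\cQ=\cQ_L(\Lambda,\Gamma)$. Consider
\[
\cQ\times\cQ\to\cQ_{L^2+L}(\Gamma,\Gamma),\qquad(\varphi,\psi)\mapsto(\varphi\circ\bar\psi,\ \psi\circ\bar\varphi).
\]
This map is invariant under the diagonal action of $\Lambda$ and equivariant for the two actions of $\Gamma$. Restrict $\mu\otimes\mu$ to $\cQ\times\bar\cX$, which is a fundamental domain for the diagonal action, and push it forward. The result is invariant. It is a Radon measure, because the set of maps fixing $1$ pulls back to $\cX\times\bar\cX$.

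By Theorem~\ref{thm:random}, the class $[\varphi\circ\bar\psi]\in\QI(\Gamma)$ lies in $\Comm(\Gamma)$ for almost every pair. By Fubini's theorem, we can fix $\psi$ such that $\Phi(\varphi)=[\varphi\circ\bar\psi]$ lies in $\Comm(\Gamma)$ for almost every $\varphi$. Define a homomorphism $\rho\colon\Lambda\to\QI(\Gamma)$ by $\rho(\lambda)=[\psi\circ\lambda\circ\bar\psi]$. Then
\[
\Phi(\gamma\varphi\lambda)=\gamma\,\Phi(\varphi)\,\rho(\lambda).
\]
As $\Comm(\Gamma)$ is countable, some fiber $Y=\Phi^{-1}(g)$ has positive measure.

The translates $\gamma Y$ are disjoint, since $\Gamma$ embeds in $\QI(\Gamma)$. Hence $\mu(Y)\leq\mu(\cX)<\infty$. The group $N=\ker\rho$ preserves $Y$. Some set $Y\cap\bar\cX\lambda$ has positive measure, and its $N$-translates are disjoint subsets of $Y$. So $N$ is finite.

The sets $\Phi^{-1}(\Gamma g\rho(\lambda))$ are $\Gamma$-invariant, and each meets $\cX$ in measure $\mu(Y)$. Distinct cosets give disjoint sets, so there are finitely many cosets $\Gamma g\rho(\lambda)$. Likewise, the $\Lambda$-invariant sets $\Phi^{-1}(\gamma g\rho(\Lambda))$ all meet $\bar\cX$ in the same positive measure, so there are finitely many cosets $\gamma g\rho(\Lambda)$. Therefore $\Gamma\cap g\rho(\Lambda)g^{-1}$ has finite index both in $\Gamma$ and in $g\rho(\Lambda)g^{-1}\cong\Lambda/N$.
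\end{proof}

\end{document}
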